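\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\newcommand{\ve}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\lc}{\preccurlyeq}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ssum}{\sideset{}{^*}\sum}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\rad}{rad}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title{A mixed moment of degree five for twisted $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Pi$ be a Hecke--Maa\ss\ cusp form for $SL_3(\mathbb Z)$. We evaluate, with a power-saving error term, the twisted mixed moment of $L(s,\Pi\otimes\chi)\ol{L(s,\chi)}^2$ over the primitive characters to a single, arbitrary admissible modulus $q$. The point $s$ is averaged smoothly along the critical line, on a scale which may be as small as a constant multiple of $1/\log q$. The conductor is $q^5$, so this moment lies beyond the threshold set by the fourth moment of Dirichlet $L$-functions.
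\end{abstract}
\maketitle

\section{Introduction}

\subsection{Moments beyond complexity four}
A useful measure of the difficulty of a moment is its complexity, the logarithm of the conductor divided by the logarithm of the size of the family. For twists by the primitive characters to one modulus $q$, this is the total degree of the $L$-functions being averaged.

In degree four, three families of moments are now known with a power saving. Young \cite{You11} evaluated the fourth moment of Dirichlet $L$-functions for prime $q$, and Wu \cite{Wu23} did so in general. The second moment of twists of a $GL(2)$ cusp form was obtained in \cite{BM15,KMS17,MQW25,Pas25}; see also \cite{BP26}. The mixed moment of $L(\frac12,f\otimes\chi)\ol{L(\frac12,\chi)}^2$, with $f$ a cusp form on $GL(2)$, is due to Blomer, Fouvry, Kowalski, Michel, and Mili\'cevi\'c \cite{BFKMM} for prime $q$, and to Tang and Wu \cite{TW25} for all admissible $q$.

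Higher degrees have been reached by summing over $q$ as well, which halves the complexity. This is how Conrey, Iwaniec, and Soundararajan \cite{CIS12} treated the sixth moment, with a short average along the critical line that was removed in \cite{CLMR24}. Recent work on mixed moments with a cuspidal factor on $GL(3)$ also averages over $q$; see \cite{GM26,LLL26}.

In this paper we keep $q$ fixed and replace the form $f$ in the mixed moment by a Hecke--Maa\ss\ cusp form $\Pi$ for $SL_3(\mathbb Z)$. The complexity is then five. Let $A(m,n)$ be the Fourier coefficients of $\Pi$, with $A(1,1)=1$, and put $A(n)=A(1,n)$. Fix a Schwartz function $w$ such that $\widehat w(\xi)=\int w(t)e^{-it\xi}dt$ is supported in $[-1,1]$. For $\Delta\ge1$ and $(a,b)=(ab,q)=1$, define
\[
\mathcal M_\Delta(q;a,b)=\frac1{\varphi^*(q)}\ssum_{\chi\bmod q}\chi(a\ol b)\int_{\mathbb R}L\big(\tfrac12+\tfrac{it}\Delta,\Pi\otimes\chi\big)\ol{L\big(\tfrac12+\tfrac{it}\Delta,\chi\big)}^{\,2}w(t)\,dt,
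\]
where the sum is over the $\varphi^*(q)$ primitive characters. The series
\[
\mathcal Z_{q,a,b}(s)=\sum_{(n,q)=1}\frac{A(bn)\tau(an)}{n^s}
\]
continues holomorphically to $\re s>\frac12$ by Lemma \ref{lemEuler}.

\begin{theorem}\label{themain}
There is an absolute constant $\delta>0$ with the following property. Let $q\not\equiv2\pmod4$, let $1\le\Delta\le\delta\log q$, and let $1\le a,b\le q^\delta$ satisfy $(a,b)=(ab,q)=1$. Then
\[
\mathcal M_\Delta(q;a,b)=\widehat w\Big(\frac{\log(b/a)}\Delta\Big)\frac{\mathcal Z_{q,a,b}(1)}{(ab)^{1/2}}+O_{\Pi,w}(q^{-\delta}).
\]
\end{theorem}

\begin{remark}
The theorem is unconditional. When $\Delta=\delta\log q$, the weight is concentrated on a bounded number of mean spacings between zeros. We do not remove this last average, so the moment at the central point itself is not evaluated here. We know of no earlier asymptotic formula of degree greater than four for an individual modulus, even with $\Delta=1$. (We leave aside $t$-averages whose conjugated factor has degree at most one, where no shifted convolution problem arises.) No attempt is made to compute $\delta$.
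\end{remark}

For $a=b=1$ the main term is an Euler product.

\begin{corollary}\label{cor}
Suppose that $\int w=1$. For $q\not\equiv2\pmod4$ and $1\le\Delta\le\delta\log q$,
\[
\mathcal M_\Delta(q;1,1)=L^{(q)}(1,\Pi)^2\prod_{p\nmid q}\Big(1-\frac{A(p,1)}{p^2}+\frac2{p^3}\Big)+O(q^{-\delta}),
\]
where $L^{(q)}$ omits the Euler factors at $p\mid q$. The main term has absolute value $\gg q^{-\ve}$.
\end{corollary}

Orthogonality turns the moment into a shifted convolution problem. Its simplest case reads as follows.

\begin{theorem}\label{thmconv}
Let $W_1,W_2$ be fixed smooth functions supported in $[1/2,3]$. For all $q,M\ge1$,
\[
\sum_{\substack{m\equiv n\bmod q\\ m\ne n,\ (mn,q)=1}}A(m)\tau(n)W_1\Big(\frac mM\Big)W_2\Big(\frac nM\Big)\ll M^{1+\ve}q^{-\delta}.
\]
\end{theorem}

This sum contains about $H=M/q$ shifts, and the bound is smaller than the trivial bound for just one of them. Expanding in characters and applying the Lindel\"of hypothesis to every term would give only $M^{1+\ve}$. Our proof distinguishes between many shifts and few shifts.

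Suppose that $H$ is large and, for simplicity, that $q$ is prime. We open $\tau(n)$, apply Poisson summation to the larger divisor, and use additive reciprocity and the Voronoi formula for $\Pi$. The Kuznetsov formula, at a level equal to the Poisson frequency $\ell$, then gives roughly
\[
\frac M{q^{1/2}}\sum_{\ell\le L}\frac1\ell\sum_{f\text{ of level }\ell}\big|\lambda_f(q)L(\tfrac12,\Pi\times f)\big|,\qquad L=(q/H)^{1/2}.
\]
Similar sequences of transformations appear in work of Topacogullari \cite{Top16}, K\i ral and Young \cite{KY21}, and Blomer and Khan \cite{BK19}. At one level, the large sieve misses the expected mean square of $L(\frac12,\Pi\times f)$ by $\ell^{1/2}$, which is too much. We recover this loss from the sum over $\ell$, by passing to the complementary level. That device is due to Deshouillers and Iwaniec \cite{DI82}, and was used for low-lying zeros by Baluyot, Chandee, and Li \cite{BCL23}. As in \cite{BM15,TW25}, the Ramanujan--Petersson conjecture is replaced by a mean value: the mean square of $\lambda_f(q)$ is at most about $q^{1/2}/L$. The outcome is $MH^{-1/4}$.

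When $H$ is a small power of $q$, any power saving for an individual shift suffices. Such a saving was first obtained by Blomer and Li \cite{BL25}, building on Munshi \cite{Mun13}. Since we need variables of unequal size, we include a short proof along the same lines.

\subsection{Notation}
The letter $\ve$ denotes a small positive number, and implied constants may depend on $\ve$, $\Pi$ and $w$. Outside Section \ref{seclevel} we work with a parameter $Z\ge2$, and all moduli and lengths are assumed to be at most $Z^{1/\ve}$. We write
\[
X\lc Y\quad\text{for}\quad X\ll Z^{O(1)}Y .
\]
Exponents written $O(1)$ are absolute; in particular they do not depend on $\ve$. Logarithms and divisor functions are $\lc1$. A quantity is \emph{negligible} if it is $O(Z^{-D})$ for every $D$, and such quantities are discarded.

A \emph{weight} is a smooth function $W$ supported in $[1/2,3]$ with $W^{(j)}\ll_jZ^{O(j)}$. Consider a function of several dyadically localized variables with such derivative bounds. By Mellin inversion it is, up to a negligible error, an integral of total mass $\lc1$ of monomials $\prod x_i^{iu_i}$ with $u_i\lc1$. We call this \emph{separating variables}. Finally, $\rad(n)$ is the product of the primes dividing $n$.

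\section{Background and auxiliary lemmas}

\subsection{The coefficients of $\Pi$}
Let $B$ be the completely multiplicative function for which $B(p)$ is the largest absolute value of a Satake parameter of $\Pi$ at $p$. By unitarity the three absolute values are $B(p),1,B(p)^{-1}$, so $B(p)\le|A(p)|+2$. The bound of Kim and Sarnak \cite{Kim03} and Rankin--Selberg theory therefore give
\begin{equation}\label{eqB}
B(n)\le n^{5/14},\qquad A(m,n)\ll(mn)^\ve B(mn),\qquad\sum_{n\le x}B(n)^2\ll x^{1+\ve}.
\end{equation}
Let $\varpi$ and $\varpi_\tau$ be the coefficients of $L(s,\Pi)^{-1}$ and $\zeta(s)^{-2}$. They are supported on $a\mid\rad(a)^3$ and $b\mid\rad(b)^2$ respectively, and $\varpi(a)\ll a^\ve\rad(a)^{5/14}$, $\varpi_\tau(b)\ll b^\ve$. Comparing Euler products, we have
\begin{equation}\label{eqsieve}
\mathbf 1_{(m,q)=1}A(m)=\sum_{a\mid(m,q^3)}\varpi(a)A\Big(\frac ma\Big),\qquad
\mathbf 1_{(n,q)=1}\tau(n)=\sum_{b\mid(n,q^2)}\varpi_\tau(b)\tau\Big(\frac nb\Big).
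\end{equation}

Below, $\pi$ is a cuspidal or unitary Eisenstein representation of $PGL(2)$, with conductor $r_\pi$ and $L(s,\pi)=\sum\lambda_\pi(n)n^{-s}$. Its local parameters are at most $p^{7/64}$ in absolute value \cite{Kim03}. If $\widetilde\Pi$ is the dual of $\Pi$, then
\begin{equation}\label{eqRS}
L(s,\widetilde\Pi\times\pi)=\sum_{(k,r_\pi)=1}\sum_n\frac{A(n,k)\lambda_\pi(n)}{(k^2n)^s}
\end{equation}
is entire and has conductor $r_\pi^3$.

\begin{lemma}\label{lemEuler}
We have
\[
\sum_n\frac{A(hn,k)\lambda_\pi(n)}{n^s}=L(s,\widetilde\Pi\times\pi)E_1(s),\qquad\mathcal Z_{q,a,b}(s)=L(s,\Pi)^2E_2(s),
\]
where $E_1,E_2$ are holomorphic for $\re s>\frac12$. For $\re s\ge\frac12+\ve$ they satisfy $E_1\ll(hkr_\pi)^\ve B(hk)$ and $E_2\ll(abq)^\ve B(b)$.
\end{lemma}
\begin{proof}
At $p\nmid hkr_\pi$, the Hecke relations show that the Euler factor of $E_1$ is $1-A(1,p)p^{-2s}+\lambda_\pi(p)p^{-3s}$. The product of these factors converges absolutely by \eqref{eqB}. At any other prime the local series converges geometrically, because $\frac5{14}+\frac7{64}<\frac12$. The factor there is $\ll p^{\ve j}B(p)^j$, where $p^j\,\|\,hk$. The same argument applies to $E_2$, whose factor at $p\nmid abq$ is $1-A(p,1)p^{-2s}+2p^{-3s}$.
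\end{proof}

\subsection{The Voronoi formula}
For a weight $W$, put $F(\alpha)=\sum_mA(m)e(m\alpha)W(m/M)$. The formula of Miller and Schmid \cite{MS06} states that for $(x,c)=1$ we have $F(x/c)=\sum_{k\mid c}F_k(x/c)$, where
\begin{equation}\label{eqVor}
F_k\Big(\frac xc\Big)=\frac ck\sum_\pm\sum_{n\ge1}\frac{A(n,k)}nS\Big(\ol x,\pm n;\frac ck\Big)\Psi_\pm\Big(\frac{k^2nM}{c^3}\Big).
\end{equation}
Here $\Psi_\pm(y)=\int_{(\sigma)}y^sG_\pm(s)\widetilde W(s)\,ds$, and $\widetilde W$ is the Mellin transform. The functions $G_\pm$ are combinations of gamma quotients. For $\sigma=\re s<\frac9{14}$ they are holomorphic by \cite{Kim03}, and $\ll_\sigma(1+|s|)^{3/2-3\sigma}$. Hence $\Psi_\pm(y)$ is negligible unless $y\lc1$, and
\begin{equation}\label{eqPsi}
y^j\Psi_\pm^{(j)}(y)\ll_jZ^{O(j+1)}y^{5/8}.
\end{equation}

\begin{lemma}\label{lemms}
If $k\mid c$ and $c\lc M^{1/2}$, then $\sum^*_{x\bmod c}|F_k(x/c)|\lc cM^{1/2}k^{-1/7}$.
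\end{lemma}
\begin{proof}
Put $\alpha_n=A(n,k)n^{-1}\Psi_\pm(k^2nM/c^3)$. We may restrict to $n\lc c^3/(k^2M)\lc c/k$, and then $\|\alpha\|_2^2\lc B(k)^2k^2M/c^3$. Two applications of orthogonality modulo $c/k$ give
\[
\ssum_{x\bmod c}\Big|\sum_n\alpha_nS\Big(\ol x,\pm n;\frac ck\Big)\Big|^2\le c\sum_{z\bmod c/k}\Big|\sum_n\alpha_ne\Big(\frac{nz}{c/k}\Big)\Big|^2\lc\frac{c^2}k\|\alpha\|_2^2.
\]
Thus $\sum_x^*|F_k(x/c)|^2\lc cMB(k)^2/k$. Now apply Cauchy--Schwarz and \eqref{eqB}.
\end{proof}

\subsection{The spectrum of $\Gamma_0(r)$}
We write $\int_{(r)}\cdots df$ for the sum over orthonormal bases of holomorphic and Maa\ss\ cusp forms of level $r$, together with the integral over the Eisenstein spectrum with measure $dt/4\pi$. The spectral parameter is $t_f$, with $t_f=i(\kappa-1)/2$ in weight $\kappa$.

Let $\rho_f(n)$ be the coefficient of $(4\pi n)^{\kappa/2}e(nz)$ in the holomorphic case, and of $W_{0,it_f}(4\pi|n|y)e(nx)$ otherwise. We normalize by $\nu_f(n)=(n\Gamma(\kappa))^{1/2}\rho_f(n)$ and $\nu_f(n)=(n/\cosh\pi t_f)^{1/2}\rho_f(n)$, respectively. For $K\ge1$ and a finite sequence $(\alpha_n)_{n\ge1}$, set
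\[
\Q_r(\alpha;K)=\int_{(r),\ |t_f|\le K}\Big|\sum_n\alpha_n\nu_f(n)\Big|^2df .
\]
This does not depend on the bases. We denote by $\mathbf 1_h$ the indicator sequence of $\{h\}$. If $\alpha$ is supported on $n\asymp P$, the spectral large sieve \cite[Theorem 2]{DI82} gives
\begin{equation}\label{eqLS}
\Q_r(\alpha;K)\ll(K^2+P^{1+\ve}/r)\|\alpha\|_2^2 .
\end{equation}

The bases can be chosen so that each $f$ belongs to a representation $\pi$ with $r_\pi\mid r$, each $\pi$ accounts for $\tau(r/r_\pi)$ forms, and
\begin{equation}\label{eqold}
\nu_f(n)=r^{-1/2}\sum_{h\mid(n,r/r_\pi)}\xi_f(h)h^{1/2}\lambda_\pi(n/h),\qquad\xi_f(h)\ll\big(r(1+|t_f|)\big)^\ve .
\end{equation}
If $f$ is a cuspidal newform, then also $|\xi_f(1)|\gg(r(1+|t_f|))^{-\ve}$. See \cite[Section 5]{BM15}, \cite[Section 3]{BK19} and \cite[Section 8]{You19}. The Eisenstein representations are indexed by $t\in\mathbb R$ and a primitive character $\psi$ of conductor $c_\psi$. They have $r_\pi=c_\psi^2$ and $L(s,\pi)=L(s+it,\psi)L(s-it,\ol\psi)$.

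\begin{lemma}[Kuznetsov formula]\label{lemKuz}
Let $(u,\ell)=1$, $r=u\ell$, $h\ge1$ and $X>0$, and let $W$ be a weight. With $K=Z^{O(1)}(1+X)$ we have, up to a negligible error,
\[
\sum_n\alpha_n\sum_{\substack{u\mid c\\(c,\ell)=1}}\frac{S(n\ol\ell,\pm h;c)}{c\sqrt\ell}W\Big(\frac{\sqrt{hn}}{Xc\sqrt\ell}\Big)\lc\frac{1+X^{-1/4}}{1+X}\,\Q_r(\alpha;K)^{\frac12}\Q_r(\mathbf 1_h;K)^{\frac12}.
\]
\end{lemma}
\begin{proof}
Up to a phase independent of $n$ and $c$, these are the Kloosterman sums of $\Gamma_0(r)$ for the cusps $\infty$ and $1/u$, with moduli $c\sqrt\ell$; see \cite[(1.6)]{DI82}. Apply \cite[Theorem 1]{DI82}. Exceptional parameters satisfy $|t_f|\le7/64$, so the standard bounds for the Bessel transforms (\cite[Lemma 7.1]{DI82}, \cite[Section 2]{BHM07}) show that they are $\lc(1+X^{-1/4})/(1+X)$, and negligible for $|t_f|>K$. Now use Cauchy--Schwarz. The Atkin--Lehner involution and the reflection $z\mapsto-\ol z$ are unitary and preserve spectral parameters. So the mean square of the coefficient of index $\pm h$ at $1/u$ is at most $\Q_r(\mathbf 1_h;K)$.
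\end{proof}

\subsection{Whittaker functions}
For a spectral parameter $t$ and $j\in\mathbb Z$, put
\[
\cW_{j,t}(y)=W_{j,it}(4\pi y)\,\big|\Gamma(\tfrac12+j+it)\Gamma(\tfrac12+j-it)\big|^{-1/2}\qquad(y>0).
\]
The Maa\ss\ operators send $f$ either to zero or to a form of weight $2j$. After normalization, the $n$-th Fourier coefficient of this form, for $n\ge1$, is $\nu_f(n)n^{-1/2}\cW_{j,t_f}(ny)$ times a factor of size $\asymp1$ independent of $n$. Up to phases, the nonzero $\cW_{j,t}$ are the restrictions to $y>0$ of an orthonormal basis of the Kirillov model; see \cite[Section 4]{BrM05} and \cite[Section 2]{BH10}. Hence, in $L^2((0,\infty),dy/y)$,
\begin{equation}\label{eqPar}
\sum_j|\langle\omega,\cW_{j,t}\rangle|^2=\|\omega\|^2 .
\end{equation}

\begin{lemma}\label{lemWh}
Fix $\omega\in C_c^\infty(1,2)$ with $\|\omega\|=1$, and put $\omega_u(y)=\omega(y)y^{iu}$. There is a constant $C_0$ such that, for $K,X\ge1$,
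\begin{align}
\sum_{|j|\le C_0K^2}|\langle\omega,\cW_{j,t}\rangle|^2&\ge\tfrac12\qquad\text{if }|t|\le K,\label{eqWh1}\\
\sum_j\Big(1+\frac{|j|}X\Big)^{-2}|\langle\omega_u,\cW_{j,t}\rangle|^2&\ll(1+|u|)^4\Big(1+\frac{|t|^2}X\Big)^{-2}.\label{eqWh2}
\end{align}
\end{lemma}
\begin{proof}
Let $\lambda=\frac14+t^2$ and $\mathcal D\phi=4\pi^2y^2\phi-y(y\phi)''$. Whittaker's equation and integration by parts give
\[
\langle\mathcal D\phi,\cW_{j,t}\rangle=\lambda\langle\phi,\cW_{j,t}\rangle+4\pi j\langle y\phi,\cW_{j,t}\rangle .
\]
Taking $\phi=\omega/y$ and using \eqref{eqPar}, we get $\sum_jj^2|\langle\omega,\cW_{j,t}\rangle|^2\ll(1+|\lambda|)^2$. This proves \eqref{eqWh1}. Taking $\phi=\omega_u$, we see that $\lambda^2$ times the left side of \eqref{eqWh2} is $\ll\|\mathcal D\omega_u\|^2+X^2$. That left side is also at most $1$, and \eqref{eqWh2} follows.
\end{proof}

\section{Reduction of Theorem \ref{themain} to two convolution estimates}

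Let $W_1,W_2$ be weights, and suppose that $M\lc N\lc M$. Fix a smooth function $\rho:(0,\infty)\to[0,1]$ with $\rho(x)+\rho(1/x)=1$ and $\rho(x)=0$ for $x\ge2$. Put
\[
\tau_d(n)=2\sum_{c\mid n,\ (c,d)=1}\rho(c/\sqrt n),
\]
so that $\tau_d(n)=\tau(n)$ when $(n,d)=1$. The following two estimates are proved in Sections \ref{secmany} and \ref{secone}.

\begin{theorem}\label{thmmany}
Let $a,b,d\ge1$ with $(b,ad)=1$, and put $g=(a,d)$ and $H=M/d$. Then
\[
\Sigma:=\sum_{am\equiv bn\bmod d}A(m)\tau_d(n)W_1\Big(\frac{am}M\Big)W_2\Big(\frac{bn}N\Big)\lc H+M\min\Big\{\Big(\frac bg\Big)^{2/5},\frac{ab}{H^{1/8}}\Big\}.
\]
\end{theorem}

\begin{theorem}\label{thmone}
There is an absolute constant $0<\delta_0<1$ such that, for $a,b\ge1$ and $h\ne0$,
\[
D:=\sum_{am-bn=h}A(m)\tau(n)W_1\Big(\frac{am}M\Big)W_2\Big(\frac{bn}N\Big)\lc(ab)^{-2/5}M^{1-\delta_0}.
\]
\end{theorem}

Together they control all off-diagonal terms.

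\begin{lemma}\label{lemoff}
Let $d\mid q$, $(a,b)=(ab,q)=1$ and $a,b\lc1$. For an absolute constant $\delta_1>0$,
\[
E:=\frac d{qM}\sum_{\substack{am\equiv bn\bmod d\\ am\ne bn,\ (mn,q)=1}}A(m)\tau(n)W_1\Big(\frac{am}M\Big)W_2\Big(\frac{bn}N\Big)\lc q^{-\delta_1}.
\]
\end{lemma}
\begin{proof}
Put $H=M/d$. There are $\lc H$ values of $am-bn$, and none unless $d\lc M$. Remove the condition $(mn,q)=1$ by \eqref{eqsieve} and apply Theorem \ref{thmone} to each shift. Since $\frac5{14}<\frac25$, this gives
\begin{equation}\label{eqfew}
E\lc(d/q)Hd^{-\delta_0}\le Hq^{-\delta_0}.
\end{equation}

Now let $H\ge1$. By Lemma \ref{lemEuler}, the terms with $am=bn$ have sum $\lc M^{1/2}$. Adding them changes $E$ by $\lc q^{-1/2}$. Let $q_d$ be the product of the primes dividing $q$ but not $d$. Given $(m,q)=1$, the congruence forces $(n,d)=1$. We may therefore replace $(n,q)=1$ by $(n,q_d)=1$, remove this condition by \eqref{eqsieve}, and write $\tau_d$ for $\tau$. After that we remove $(m,q)=1$.

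We obtain $\lc1$ sums indexed by $a_1\mid q^3$ and $b_1\mid q_d^2$, with coefficients $\varpi(a_1)\varpi_\tau(b_1)$. Put $j=(a_1,b_1)$, which is coprime to $d$. Each sum has the form $\Sigma$, with parameters $aa_1/j$, $bb_1/j$, $M/j$, $N/j$ and $g=(a_1,d)$. By Theorem \ref{thmmany} its contribution to $E$ is
\[
\lc q^{-9/14}+\frac{d\rad(a_1)^{5/14}}{qj}\min\Big\{\Big(\frac{b_1}{jg}\Big)^{2/5},\frac{a_1b_1}{H^{1/8}}\Big\}.
\]
Let $\mathfrak r=\rad(a_1b_1)$. With the second choice in the minimum, the last term is at most $\mathfrak r^6H^{-1/8}$. With the first choice, consider a prime $p\mid\mathfrak r$. If $p\mid d$, then $p\mid g$ and $p\nmid b_1$, so $p$ contributes at most $p^{5/14-2/5}=p^{-3/70}$. If $p\nmid d$, then $p\mid q/d$. In that case $p$ contributes at most $p^{5/14-1}$, $p^{4/5-1}$ or $p^{5/14+2/5-2}$, according as it divides only $a_1$, only $b_1$, or both. Consequently
\[
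E\lc q^{-1/2}+\max_{\mathfrak r\ge1}\min\{\mathfrak r^{-3/70},\mathfrak r^6H^{-1/8}\}\le q^{-1/2}+H^{-1/1128}.
\]
We use this for $H>q^{\delta_0/2}$, and \eqref{eqfew} otherwise.
\end{proof}

Theorem \ref{thmconv} is the case $d=q$, $a=b=1$, with $Z$ a small power of $qM$.

\begin{proof}[Proof of Theorem \ref{themain} and Corollary \ref{cor}]
Take $Z=q^\delta$. Let $U$ be smooth, equal to $1$ on $[0,1]$ and zero on $[2,\infty)$. The $L$-functions in the moment are entire, and their product has conductor $q^5$. Mellin inversion and a shift of the contour far to the left show that the product equals its Dirichlet series truncated by $U(mn/q^6)$, with error $O(q^{-1}(1+|t|)^{O(1)})$. By orthogonality of primitive characters, $\mathcal M_\Delta(q;a,b)$ is therefore, up to $O(q^{-1})$,
\[
\sum_{d\mid q}\frac{\varphi(d)\mu(q/d)}{\varphi^*(q)}\sum_{\substack{am\equiv bn\bmod d\\(mn,q)=1}}\frac{A(m)\tau(n)}{(mn)^{1/2}}\,\widehat w\Big(\frac{\log(m/n)}\Delta\Big)U\Big(\frac{mn}{q^6}\Big).
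\]
The diagonal terms $m=bk$, $n=ak$ contribute
\[
\widehat w\Big(\frac{\log(b/a)}\Delta\Big)\frac1{(ab)^{1/2}}\sum_{(k,q)=1}\frac{A(bk)\tau(ak)}kU\Big(\frac{abk^2}{q^6}\Big).
\]
By Lemma \ref{lemEuler}, the last sum is $\mathcal Z_{q,a,b}(1)$ with an error $\lc q^{-1/2}$.

In the remaining terms, localize $am\asymp M$ and $bn\asymp N$, and separate variables. Since $e^\Delta\le Z$, we have $M\lc N\lc M$. Also $q\lc\varphi^*(q)$ for $q\not\equiv2\pmod4$. Lemma \ref{lemoff} bounds the total by $q^{O(\delta)-\delta_1}$, which is $O(q^{-\delta})$ if $\delta$ is a small enough absolute constant.

The Euler product in the corollary was computed in the proof of Lemma \ref{lemEuler}. Its factors are nonzero, since $|A(p,1)|\le3p^{5/14}<p^2$. As $L(1,\Pi)\ne0$, the lower bound follows.
\end{proof}

\section{Spectral sums averaged over the level}\label{seclevel}

In this section $W$ is a fixed smooth function supported in $[1/2,3]$. We consider the sequences
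\begin{equation}\label{eqbeta}
\beta_n=A(n,k)n^{-1/2+iu}W(n/P)\qquad(k\ge1,\ P\ge\tfrac13,\ u\in\mathbb R).
\end{equation}

\begin{theorem}\label{thmlevel}
For $R,K\ge1$ we have
\[
\sum_{r\le R}\Q_r(\beta;K)\ll(kPRK)^\ve(1+|u|)^{O(1)}B(k)^2K^{9/2}R.
\]
\end{theorem}

We switch levels directly on Poincar\'e series, which treats all parts of the spectrum at once. The angular localization used below is in the spirit of the analytic newvectors of Jana and Nelson \cite{JN19}.

\subsection{Poincar\'e series}
Give $\mathbf g\in G=PSL_2(\mathbb R)$ the Iwasawa coordinates $(x,y,\theta)$, with $\theta\in\mathbb R/\pi\mathbb Z$ and measure $dx\,dy\,d\theta/\pi y^2$. The bottom row of $\mathbf g$ is $\pm y^{-1/2}(-\sin\theta,\cos\theta)$. Let $\gamma\in PSL_2(\mathbb Z)$ have lower left entry $c_\gamma$, and let $(x',y',\theta')$ be the coordinates of $\gamma\mathbf g$. The determinant of the two bottom rows gives
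\begin{equation}\label{eqdet}
|c_\gamma|=\frac{|\sin\phi|}{\sqrt{yy'}},\qquad\text{where }\phi\equiv\theta'-\theta\bmod\pi,\quad|\phi|\le\frac\pi2 .
\end{equation}

Let $\alpha$ be supported in $[P/2,3P]$, and let $\omega$ be as in Lemma \ref{lemWh}. Put
\[
\mathcal F(\mathbf g)=\sum_n\ol{\alpha_n}\,n^{1/2}y\,\omega(ny)e(nx),\qquad\mathcal F_{j,u}(\mathbf g)=\mathcal F(\mathbf g)(Py)^{iu}e^{2ij\theta},
\]
and $\mathcal P_{r,j,u}(\mathbf g)=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma_0(r)}\mathcal F_{j,u}(\gamma\mathbf g)$. This function has weight $2j$, compact support modulo $\Gamma_0(r)$, and mean zero. Unfolding its spectral coefficients and applying Parseval's identity, we find
\begin{equation}\label{eqnorm}
\|\mathcal P_{r,j,u}\|^2\asymp\int_{(r)}\Big|\sum_n\alpha_nn^{iu}\nu_f(n)\Big|^2|\langle\omega_u,\cW_{j,t_f}\rangle|^2\,df .
\end{equation}

Choose $\Phi\in C_c^\infty(-1,1)$ such that $\widehat\Phi(\xi)=\int\Phi(\phi)e^{-2i\xi\phi}d\phi$ is nonnegative, and at least $1$ on $[-1,1]$. Let $J=C_0K^2$ with $C_0$ large. Then $\sum_j\widehat\Phi(j/J)e^{2ij\phi}=\pi J\Phi(J\phi)$ for $|\phi|\le\pi/2$. By \eqref{eqWh1}, \eqref{eqnorm} and unfolding,
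\begin{equation}\label{eqgeo}
\begin{split}
\Q_r(\alpha;K)&\ll\sum_j\widehat\Phi(j/J)\|\mathcal P_{r,j,0}\|^2\\
&=\pi J\int_{\Gamma_\infty\backslash G}\ \sum_{\gamma\in\Gamma_\infty\backslash\Gamma_0(r)}\mathcal F(\gamma\mathbf g)\ol{\mathcal F(\mathbf g)}\,\Phi(J\phi)\,d\mathbf g .
\end{split}
\end{equation}
The identity coset contributes $O(J\|\alpha\|_2^2)$. In every nonzero term we have $y\asymp y'\asymp1/P$.

\begin{lemma}\label{lemsingle}
We have $\Q_r(\mathbf 1_h;K)\ll K^2+Kh^{1/2+\ve}(h,r)^{1/2}/r$.
\end{lemma}
\begin{proof}
Use \eqref{eqgeo} with $\alpha=\mathbf 1_h$ and $P=h$. By \eqref{eqdet}, only $c=|c_\gamma|\ll h/J$ occur. For $c\ge1$, unfolding in $x$ gives $S(h,h;c)$ times an integral over a region with $y\asymp1/h$ and $|x|\ll1/c$. This region has area $O(h/c)$, and the integrand is $O(1/h)$. Hence
\[
\Q_r(\mathbf 1_h;K)\ll J+J\sum_{r\mid c,\ c\ll h/J}\frac{|S(h,h;c)|}c,
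\]
and Weil's bound completes the proof.
\end{proof}

\begin{lemma}\label{lemswitch}
Put $X_c=P/(cR)$. For $R,K\ge1$ and every fixed $D>0$,
\begin{multline*}
\sum_{R\le r<2R}\Q_r(\alpha;K)\ll K^2R\|\alpha\|_2^2\\
+\sum_{c\le P/(RK^2)}\frac{K^2}{X_c}\sum_{\iota\ge0}2^{-4\iota}\int_{\mathbb R}\Q_c\big((\alpha_nn^{iu});2^\iota X_c^{1/2}\big)\frac{du}{(1+|u|)^D}.
\end{multline*}
\end{lemma}
\begin{proof}
Let $V\ge0$ be smooth, supported in $[1/2,3]$, and at least $1$ on $[1,2]$. Multiply \eqref{eqgeo} by $V(r/R)$ and sum over $r$. The identity cosets give the first term. Any other coset in $\Gamma_\infty\backslash PSL_2(\mathbb Z)$ receives the weight
\[
\sum_{r\mid c_\gamma}V\Big(\frac rR\Big)=\sum_{c\mid c_\gamma}V\Big(\frac{|c_\gamma|}{cR}\Big)=\sum_{c\mid c_\gamma}V\Big(\frac{X_c|\sin\phi|}z\Big),\qquad z=P\sqrt{yy'},
\]
by \eqref{eqdet}. The remaining contribution is thus
\begin{equation}\label{eqsw}
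\pi J\sum_{c\ge1}\int_{\Gamma_\infty\backslash G}\ \sum_{\gamma\in\Gamma_\infty\backslash\Gamma_0(c)}\mathcal F(\gamma\mathbf g)\ol{\mathcal F(\mathbf g)}\,\mathcal K_c(\phi,z)\,d\mathbf g,
\end{equation}
where $\mathcal K_c(\phi,z)=\Phi(J\phi)V(X_c|\sin\phi|/z)V_1(z)$. Here $V_1\in C_c^\infty(0,\infty)$ is fixed and equals $1$ on the range of $z$. The identity coset may be included in \eqref{eqsw}, because $\mathcal K_c(0,z)=0$.

The kernel vanishes unless $X_c\gg J$, which implies $X_c\ge K^2$ when $C_0$ is large. It is supported on $|\phi|\ll1/X_c$, and $\partial_\phi^{j_1}\partial_z^{j_2}\mathcal K_c\ll X_c^{j_1}$. Therefore
\[
\mathcal K_c(\phi,z)=\sum_j\int_{\mathbb R}\widehat{\mathcal K}_c(j,u)e^{2ij\phi}z^{2iu}du,\qquad\widehat{\mathcal K}_c(j,u)\ll\frac{(1+|j|/X_c)^{-2}}{X_c(1+|u|)^{D+4}}.
\]
The integral in \eqref{eqsw} folds back to $\sum_j\int\widehat{\mathcal K}_c(j,u)\langle\mathcal P_{c,j,u},\mathcal P_{c,j,-u}\rangle\,du$. Bound the inner product by the sum of the squared norms, insert \eqref{eqnorm}, and sum over $j$ with \eqref{eqWh2}. A dyadic division of $|t_f|$ gives the lemma.
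\end{proof}

\subsection{Proof of Theorem \ref{thmlevel}}
For $\re s=\frac12+\ve$, put
\[
\mathcal T(R,K;s)=\int_{r_\pi\le R,\ |t_\pi|\le K}|L(s,\widetilde\Pi\times\pi)|^2\frac{d\pi}{r_\pi}.
\]
The measure $d\pi$ counts cuspidal $\pi$, and is $\sum_\psi\int dt$ on the Eisenstein part. In this proof, $\lesssim$ hides a factor $(kPRK)^{O(\ve)}$ and an absolute power of $1+|u|+|s|$. Such powers are harmless, since all integrals over $u$ and $s$ carry rapidly decaying weights.

\emph{From sequences to $L$-functions.} By \eqref{eqold}, Mellin inversion and Lemma \ref{lemEuler},
\[
\sum_n\beta_n\nu_f(n)\lesssim\frac{B(k)B(r/r_\pi)}{r^{1/2}}\int_{(\frac12+\ve)}\big|L(s,\widetilde\Pi\times\pi)\widetilde W(s-\tfrac12+iu)\big|\,|ds|.
\]
By \eqref{eqB}, the sum of $B(r/r_\pi)^2/r$ over the multiples $r\le R$ of $r_\pi$ is $\lesssim1/r_\pi$. Hence, for every $P$,
\begin{equation}\label{eqQT}
\sum_{r\le R}\Q_r(\beta;K)\lesssim B(k)^2\int_{(\frac12+\ve)}\mathcal T(R,K;s)\,|\widetilde W(s-\tfrac12+iu)|\,|ds|.
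\end{equation}

\emph{From $L$-functions to short sequences.} In the Eisenstein part of $\mathcal T$, the $L$-function is a product of two twists of $\widetilde\Pi$. The square of one is $\lesssim(c_\psi K)^{3/2}$ by convexity. The square of the other, summed over $\psi$ of conductor $c_\psi$ and integrated over $|t|\le K$, satisfies the same bound by the approximate functional equation and the mean value theorem. So this part is $\lesssim\sum_{c\le\sqrt R}cK^3\le RK^3$.

For cuspidal $\pi$ with $R\le r_\pi<2R$, the analytic conductor of \eqref{eqRS} is $\lesssim(RK^2)^3$. Apply the approximate functional equation \cite[Theorem 5.3]{IK04} and partition the $n$-sum dyadically. Write the cutoff as a Mellin integral, so that the gamma factors and the conductor leave the sum. The dual sum is the complex conjugate of a sum of the same shape. Now use Cauchy--Schwarz, the bound $\sum_{k\le x}B(k)/k\ll x^\ve$, and the lower bound for $\xi_f(1)$. This bounds the contribution of these $\pi$ by an average, of total mass $\lesssim1$, of the quantities
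\begin{equation}\label{eqshort}
B(k)^{-2}\sum_{R\le r<2R}\Q_r(\beta;K)\qquad\text{with }k^2P\lesssim(RK^2)^{3/2}.
\end{equation}

\emph{First pass.} We have $\|\beta\|_2^2\lesssim B(k)^2$, so \eqref{eqLS} bounds \eqref{eqshort} by $(RK^2)^{3/2}$. Thus $\mathcal T\lesssim(RK^2)^{3/2}$, and \eqref{eqQT} gives, for every $P$,
\begin{equation}\label{eqweak}
\sum_{r\le R}\Q_r(\beta;K)\lesssim B(k)^2(RK^2)^{3/2}.
\end{equation}

\emph{Second pass.} Estimate \eqref{eqshort} by Lemma \ref{lemswitch} instead, and use \eqref{eqweak} on each dyadic range $c\asymp C\le P/(RK^2)$. Since $CX_C=P/R$, the sum over $\iota$ converges, and \eqref{eqshort} is
\[
\lesssim K^2R+\max_C\frac{K^2CR}P\Big(\frac PR\Big)^{3/2}\lesssim K^2R+K^{9/2}R^{3/4}.
\]
Hence $\mathcal T\lesssim K^{9/2}R$, and another application of \eqref{eqQT} proves the theorem.\qed

\section{Many shifts}\label{secmany}
Here we prove Theorem \ref{thmmany}. We shall show that for $H\ge1$,
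\begin{equation}\label{eqgoal}
\Sigma\lc H+M\Big(\frac bg\Big)^{1/2}\Big(\frac{ab}H\Big)^{1/4}+\frac{Mb^{1/4}}{g^{1/2}H^{1/8}}.
\end{equation}
This is enough. Indeed, $m$ determines $n$ modulo $d$, so trivially $\Sigma\lc M/a+MH/(ab)$. As $a\ge g$, this proves the theorem for $H<1$. For $H\ge1$, the second bound of the theorem is immediate from \eqref{eqgoal}. The first follows from the trivial bound if $H/(ab)\le(b/g)^{2/5}$, and from \eqref{eqgoal} otherwise.

Put $a'=a/g$, $d'=d/g$ and $M_1=M/a$. Then $a',b,d'$ are pairwise coprime, and $d'/M_1=a'/H$.

\subsection{Poisson summation and reciprocity}
Open $\tau_d(n)$ by writing $n=cn'$, with $(c,d)=1$ and $c\ll(N/b)^{1/2}$. Let $W_c(y)=W_2(y)\rho(c\sqrt{b/(Ny)})$, and let $\widehat W_c(\xi)=\int W_c(y)e(-\xi y)dy$. Poisson summation in $n'$ modulo $d$ gives
\[
\Sigma=\frac{2N}d\sum_{(c,d)=1}\frac1{bc}\sum_{\ell\in\mathbb Z}\widehat W_c\Big(\frac{\ell N}{bcd}\Big)\sum_mA(m)e\Big(\frac{\ell a'm\,\ol{bc}}{d'}\Big)W_1\Big(\frac m{M_1}\Big).
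\]
Since $L(s,\Pi)$ is entire, the inner sum is $\lc1$ when $\ell=0$. These terms contribute $\lc H$.

For the other terms we may assume $|\ell|\lc bc/H$. By reciprocity,
\[
e\Big(\frac{\ell a'm\,\ol{bc}}{d'}\Big)=e\Big(-\frac{\ell a'm\,\ol{d'}}{bc}\Big)e\Big(\frac{\ell am}{bcd}\Big),
\]
and the argument of the last factor is $\lc1$. We can therefore localize $|\ell|$ and $c$ dyadically and separate variables. Next we reduce the fraction, writing
\[
a'|\ell|=j\ell_1,\qquad bc=jc_1,\qquad(\ell_1,c_1)=1 .
\]
The conditions on the new variables are $a'\mid j\ell_1$, $b\mid jc_1$ and $(jc_1,d)=1$. For fixed $j$ we have $\ell_1\asymp L$ and $c_1\asymp C$, where
\begin{equation}\label{eqCL}
jC\lc(bM)^{1/2},\qquad L/C\lc a'/H .
\end{equation}

\subsection{The Voronoi and Kuznetsov formulae}
Apply \eqref{eqVor} modulo $c_1$, and write $c_1=kc_2$. The Kloosterman sums are $S(n\ol{\ell_1},\pm d';c_2)$. Remove the condition $(c_2,d)=1$ by M\"obius inversion, with a divisor $d_1\mid d$, and localize $n\asymp P$. Put
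\[
a_2=\frac{a'}{(a',j)},\qquad b_2=\frac b{(b,jk)},\qquad v=a_2b_2d_1 .
\]
Since $(a',b)=1$, we have
\begin{equation}\label{eqv}
\max\{d_1,\ a'bd_1/(jk)\}\le v\le a'bd_1 .
\end{equation}
It remains to bound $\sum_{j,k}\Sigma_{j,k}/(jk)$ for $\lc1$ choices of the other parameters. Here
\begin{multline*}
\Sigma_{j,k}=H\sum_{\substack{\ell_1\asymp L,\ a_2\mid\ell_1\\(\ell_1,b_2d_1)=1}}\Big|\sum_n\frac{A(n,k)}nW_0\Big(\frac nP\Big)\\
\times\sum_{\substack{b_2d_1\mid c_2\\(c_2,\ell_1)=1}}S(n\ol{\ell_1},\pm d';c_2)W\Big(\frac{kc_2}C\Big)\Psi\Big(\frac{nM_1}{kc_2^3}\Big)\Big|,
\end{multline*}
the function $W_0$ is fixed, $W$ is a weight, and $\Psi$ is one of $\Psi_\pm$. Set
\[
y=\frac{k^2PM_1}{C^3},\qquad X=\frac kC\Big(\frac{d'P}L\Big)^{1/2},\qquad Y=\Big(\frac{a'C}{HL}\Big)^{1/2},\qquad\cL=\frac{(bM)^{1/2}}H .
\]
Then $X=y^{1/2}Y$. We may assume $y\lc1$, and \eqref{eqCL} gives $1\lc Y$. Write $\ell_1=a_2\ell_2$. By \eqref{eqCL},
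\begin{equation}\label{eql2}
\ell_2\ll\frac{jL}{a'}=\frac{jC}{HY^2}\lc\frac{\cL}{Y^2}.
\end{equation}

Use \eqref{eqPsi} to separate the variables $n$, $\ell_1$ and $\sqrt{d'n/\ell_1}/c_2\asymp X$. Then apply Lemma \ref{lemKuz} at level $r=v\ell_2$. With $\beta$ as in \eqref{eqbeta}, for some $u\lc1$ independent of $\ell_2$, we obtain
\[
\Sigma_{j,k}\lc H\,\frac{y^{5/8}CL^{1/2}}{kP^{1/2}}\cdot\frac{1+X^{-1/4}}{K}\sum_{\ell_2}\Q_r(\beta;K)^{\frac12}\Q_r(\mathbf 1_{d'};K)^{\frac12},
\]
where $K=Z^{O(1)}(1+X)\lc Y$. We have $1+X^{-1/4}\lc y^{-1/8}$ and
\[
\frac{y^{1/2}CL^{1/2}}{kP^{1/2}}=\Big(\frac{M_1L}C\Big)^{1/2}=\frac{\sqrt{d'}}Y .
\]
Cauchy--Schwarz now yields
\begin{equation}\label{eqCS}
\Sigma_{j,k}\lc\frac{H\sqrt{d'}}{K^2}\Big(\sum_{\ell_2}\Q_r(\mathbf 1_{d'};K)\Big)^{\frac12}\Big(\sum_{\ell_2}\Q_r(\beta;K)\Big)^{\frac12}.
\end{equation}

\subsection{The two spectral sums}
Since $(d',r)\le d_1(d',\ell_2)$, Lemma \ref{lemsingle} and \eqref{eql2} give
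\[
\sum_{\ell_2}\Q_r(\mathbf 1_{d'};K)\lc K\Big(\cL+\frac{(d'd_1)^{1/2}}v\Big).
\]
We estimate the second sum in two ways. Theorem \ref{thmlevel}, applied to all levels $r\lc v\cL/Y^2$, bounds it by $B(k)^2K^{5/2}v\cL$. The large sieve \eqref{eqLS} bounds it by $B(k)^2(\cL+P/v)$, and by \eqref{eqCL} and \eqref{eqv},
\[
\frac Pv\lc\frac{(jC)^3}{M_1a'bd_1}\lc\frac{g(bM)^{1/2}}{d_1}=\frac{gH\cL}{d_1}.
\]
Therefore
\[
\sum_{\ell_2}\Q_r(\beta;K)\lc B(k)^2K^{5/2}\cL\,\Theta,\qquad\Theta=\min\Big\{v,1+\frac{gH}{d_1}\Big\}.
\]
Taking geometric means and using \eqref{eqv} and $H\ge1$, we find
\begin{gather*}
\Theta\le1+\Big(\frac{vgH}{d_1}\Big)^{1/2}\ll(abH)^{1/2},\\
\frac{d_1^{1/2}\Theta}v\le1+\frac{d_1^{1/2}}{v^{1/4}}\Big(\frac{gH}{d_1}\Big)^{1/4}\ll(gH)^{1/4}.
\end{gather*}
Insert these bounds into \eqref{eqCS}. The powers of $K$ combine to $K^{-1/4}\le1$. Since $\cL=(d'bg/H)^{1/2}$ and $Hd'=M/g$, we arrive at
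\[
\Sigma_{j,k}\lc B(k)\frac Mg\Big\{\Big(\frac{bg}H\Big)^{1/2}(abH)^{1/4}+\Big(\frac{bg}H\Big)^{1/4}(gH)^{1/8}\Big\}.
\]
Finally, $\sum_{j,k}B(k)/(jk)\lc1$ by \eqref{eqB}. This proves \eqref{eqgoal}, and with it Theorem \ref{thmmany}.\qed

\section{A single shift}\label{secone}
We now prove Theorem \ref{thmone}. By Cauchy--Schwarz, $D\lc M(ab)^{-1/2}$. Taking a weighted geometric mean, it suffices to show that $D\lc(ab)^{O(1)}M^{1-\eta/2}$ for some absolute $\eta>0$. Replacing $Z$ by $abZ$, we may assume $a,b\lc1$. We may also assume that $M$ is large, $Z\le M$ and $|h|\lc M$. Write
\[
D=\int_0^1F(a\alpha)G(-b\alpha)e(-h\alpha)\,d\alpha,
\]
where $F(\alpha)=\sum A(m)e(m\alpha)W_1(am/M)$ and $G(\alpha)=\sum\tau(n)e(n\alpha)W_2(bn/N)$.

\subsection{Jutila's approximation}
Let $R=M^{1/3+\eta}$, $S=M^{1/6}$ and $C=RS$. Let $\mathcal C$ be the set of products $rp$ of primes $r\in[R,2R]$ and $p\in[S,2S]$ not dividing $abh$. Then $\Lambda=\sum_{c\in\mathcal C}\varphi(c)\gg C^2/\log^2M$. Define
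\[
I(\alpha)=\frac M{2\Lambda}\sum_{c\in\mathcal C}\ \ssum_{x\bmod c}\mathbf 1_{\|\alpha-x/c\|\le1/M}.
\]
Jutila's lemma \cite{Jut92} (see also \cite{Mun13}) gives $\|1-I\|_2^2\ll C^{2+\ve}M/\Lambda^2\lc M^{-2\eta}$. The fractions $x/c$ are $\gg C^{-2}$ apart, so also $I\lc1$ pointwise. Let $\widetilde D$ be the integral for $D$ with $I(\alpha)$ inserted.

Opening $\tau$ as in Section \ref{secmany}, applying Poisson summation to the larger divisor and reducing fractions, we get
\[
G(\alpha)\lc1+\sum_{c\ll\sqrt N}\frac Mc\ssum_{x\bmod c}\mathbf 1_{\|\alpha-x/c\|\le Z^{O(1)}/M}.
\]
By the spacing of these fractions, only $\lc1$ terms are nonzero at any $\alpha$. Let $C_1=M^{(1-\eta)/2}$. The constant term and the terms with $c>C_1$ are $\lc M/C_1$. They contribute $\lc(M/C_1)\|F\|_2\|1-I\|_2\lc M^{1-\eta/2}$ to $D-\widetilde D$. For the other terms we use $I\lc1$. Their contribution is
\[
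\lc\max_{\beta\lc1/M}\ \sum_{c\le C_1}\frac1c\sum_{x\bmod bc}\Big|F\Big(\frac x{bc}+\beta\Big)\Big|\lc C_1M^{1/2}
\]
by Lemma \ref{lemms}, with $e(m\beta)$ absorbed into the weight. Thus
\begin{equation}\label{eqapprox}
D-\widetilde D\lc M^{1-\eta/2}.
\end{equation}

\subsection{The factorable moduli}
To estimate $\widetilde D$ we replace $Z$ by $ZM^\eta$, so that $C\lc M^{1/2}$. Write $\alpha=x/c+\beta$, fix $|\beta|\le1/M$, and absorb $\beta$ into the weights. The Voronoi formula for $\tau$ (see \cite[Lemma 3]{BL25}) gives
\[
G\Big(-\frac{bx}c\Big)=\frac Mc\sum_{|n|\lc1}\gamma(n,c)e\Big(\frac{n\ol{bx}}c\Big),
\]
where $\gamma(n,c)\lc1$ is independent of $x$ and $n=0$ accounts for the main term. We fix $n$ and apply \eqref{eqVor} to $F(ax/c)$. If $k>1$ then $k\ge S$, and by Lemma \ref{lemms} these terms contribute $\lc MS^{-1/7}$.

For $k=1$, opening the Kloosterman sum shows that the sum over $x$ equals
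\[
\mathfrak S(m;c)=\ssum_{y\bmod c}T_c(y)e\Big(\pm\frac{my}c\Big),\qquad T_c(y)=S(-h,n\ol b+\ol{ay};c).
\]
Here $m$ is the dual variable, which we restrict to $m\le P$ with $C\le P\lc C$. Since $(h,c)=1$, Weil's bound gives $T_c(y)\ll C^{1/2}$. Separate $m$ from $c$ by the Mellin integral for $\Psi_\pm$ on $\sigma=\frac12$, and apply Cauchy--Schwarz in $m$. The terms with $k=1$ contribute
\begin{equation}\label{eqU}
\lc C^{-1/2}\sum_r\mathcal U_r^{1/2},\qquad\mathcal U_r=\sum_{m\in\mathbb Z}U\Big(\frac mP\Big)\Big|\sum_p\xi_{r,p}\,\mathfrak S(m;rp)\Big|^2,
\end{equation}
with $|\xi_{r,p}|\le1$. We have chosen a Schwartz function $U\ge\mathbf 1_{[0,1]}$ whose Fourier transform is supported in $[-1,1]$.

Expand the square and apply Poisson summation. This gives a factor $P$ and the condition $\|y/(rp)-y'/(rp')\|\le1/P$. When $p=p'$, each $y$ allows $O(1)$ values of $y'$. These terms contribute $\lc SC^3$.

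When $p\ne p'$, we have $yp'-y'p\equiv j\pmod{rpp'}$ with $|j|\le8S<r$. Moreover $j\ne0$, since $p\nmid yp'$. Each $j$ fixes the Fourier weight and determines $y\bmod p$ and $y'\bmod p'$. By twisted multiplicativity and Weil's bound, the factors modulo $p$ and $p'$ have product $O(S)$. Modulo $r$ we have $y'\equiv\ol p(yp'-j)$, and the remaining sum has the form
\[
\sum_{\substack{y\bmod r\\ y\ne0,\ j\ol{p'}}}S(1,\gamma_1y;r)S(1,\gamma_2y;r).
\]
Here $\gamma_1,\gamma_2\in PGL_2(\mathbb F_r)$ have the distinct poles $0$ and $j\ol{p'}$. For distinct $\gamma_1,\gamma_2$ such a sum is $O(r^{3/2})$; see \cite[Section 3]{FKM15}. Summing over $p$, $p'$ and $j$, we conclude that
\[
\mathcal U_r\lc SC^3+CS^4R^{3/2}=S^2C^3(S^{-1}+R^{-1/2}).
\]
Hence \eqref{eqU} is $\lc C^2(S^{-1/2}+R^{-1/4})\lc M^{11/12}$.

Returning to the previous value of $Z$, we have shown that $\widetilde D\lc M^{1-1/42+O(\eta)}$. For a small enough absolute $\eta$, this and \eqref{eqapprox} give $D\lc M^{1-\eta/2}$. Theorem \ref{thmone} follows, and the proof of Theorem \ref{themain} is complete.\qed

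\end{document}
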